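\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{On the Erd\H{o}s--Szekeres product problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(n)$ be the least possible maximum modulus, on the unit circle, of a product $(1-z^{a_1})\cdots(1-z^{a_n})$ with positive integer exponents. We prove that for large $n$
$$f(n)\ge \exp\left(c\,\frac{(\log n)^{6/5}}{(\log\log n)^3}\right).$$
Here $c>0$ is an absolute constant. This confirms the conjecture that $f(n)$ grows faster than every power of $n$. The earlier lower bounds were of order $\sqrt n$. The estimate holds for every product of cyclotomic polynomials with a zero of order $n$ at $z=1$. The proof uses a plurisubharmonic minorant.
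\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We identify the unit circle $\T$ with $\mathbb{R}/\Z$ by means of $z=e(\theta)=e^{2\pi i\theta}$. Integrals and norms on $\T$ refer to the measure $d\theta$. For a positive integer $n$ put
$$f(n)=\inf_{a_1,\dots,a_n}\ \max_{z\in\T}\ \prod_{j=1}^n|1-z^{a_j}|,$$
where the $a_j$ are positive integers, not necessarily distinct.

Erd\H{o}s and Szekeres \cite{es} asked in 1959 how fast $f(n)$ grows. They proved that $f(n)^{1/n}\to1$ and that
\begin{equation}\label{eslow}f(n)\ge\sqrt{2n}.\end{equation}
The upper bound was improved by Atkinson \cite{atk}, Odlyzko \cite{odl} and Kolountzakis \cite{kol}. Then Belov and Konyagin \cite{bk} obtained
\begin{equation}\label{bkup}f(n)\le\exp\left(C(\log n)^4\right).\end{equation}

Much less has been proved in the other direction. Tang \cite{tang} replaced the right side of \eqref{eslow} by $2\sqrt n$, and we know of no general lower bound of larger order. Stronger bounds hold under restrictions on the exponents, see \cite{bbr,bc,bil}. The main conjecture, recorded in Borwein's book \cite[Chapter~13]{bor} as the Erd\H{o}s--Szekeres problem, is that
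\begin{equation}\label{conj}\lim_{n\to\infty}\frac{f(n)}{n^\beta}=\infty\quad\text{for every }\beta>0.\end{equation}

We will prove \eqref{conj}. The form of one lemma comes from another subject, namely sharp forms of the M. Riesz theorem. There one bounds an expression in the analytic and co-analytic parts of a function from below by a plurisubharmonic function, and then integrates. This approach goes back to Pichorides \cite{pik} and to Hollenbeck and Verbitsky \cite{hv}. We state Lemma~\ref{psh} in the form used in the paper of Kalaj \cite{kalaj}, and refer to Fu and Li \cite{fuli} for another recent application. In our problem the minorant will serve to discard an analytic part of which we have no control.

\section{Main results}
We estimate the mean oscillation of the logarithm, and we allow factors in the denominator.

\begin{theorem}\label{main}
There are absolute constants $c>0$ and $n_0$ with the following property. Let
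$$P(z)=\prod_{a\ge1}(1-z^a)^{m(a)},$$
where the $m(a)$ are integers and $n_0\le n=\sum_{a\ge1}|m(a)|<\infty$. Then
\begin{equation}\label{mainineq}
\int_{\T}\big|\log|P|\big|\ \ge\ c\,\frac{(\log n)^{6/5}}{(\log\log n)^3}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $P$ be a product of cyclotomic polynomials with a zero of order $n$ at $z=1$. If $n$ is large enough, then
$$\max_{z\in\T}|P(z)|\ge\exp\left(\frac c2\,\frac{(\log n)^{6/5}}{(\log\log n)^3}\right).$$
In particular $f(n)$ satisfies this bound, and \eqref{conj} is true.
\end{corollary}

\begin{remark}
a) The exponent $6/5$ in \eqref{mainineq} cannot be replaced by a number greater than $2$. Indeed, for $P=\prod_{a\le n}(1-z^a)$, formula \eqref{series} below and the usual bound for the Dirichlet kernel show that the integral is $O(\log^2n)$. We do not determine the exact order of $\log f(n)$. Corollary~\ref{cor} and \eqref{bkup} place it between $(\log n)^{6/5-o(1)}$ and $C(\log n)^4$.

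b) Some assumption on the zeros is needed in Corollary~\ref{cor}. The pigeonhole bound in the Prouhet--Tarry--Escott problem gives a nonzero integer polynomial, divisible by $(1-z)^n$, whose coefficients have absolute sum $O(n^2)$ (see \cite{bor}). By Corollary~\ref{cor}, products of cyclotomic polynomials cannot give solutions of polynomial size.
\end{remark}

\section{Strategy of the proof}
\begin{definition}
An upper semicontinuous function $\mathcal G:\mathbb{C}^2\to[-\infty,\infty)$ is plurisubharmonic if its restriction to each complex line is subharmonic or identically $-\infty$. It is a plurisubharmonic minorant of a function $\mathcal F$ if in addition $\mathcal G\le\mathcal F$, with equality at some point.
\end{definition}

The minorant we need is given by the inequality
\begin{equation}\label{minor}
\log|1+z|+\Re w\ \le\ 2\log(1+|z+\bar w|)+\tfrac12|w|^2 .
\end{equation}
When $z$ is replaced by an analytic function vanishing at the origin, the first term has nonnegative mean, however large that function may be.

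For a finitely supported sequence $v$ on $\Z$ write $\hat v(\theta)=\sum_xv(x)e(x\theta)$, and let $\|v\|_p$ be its $\ell^p$ norm. Extend $m$ to an even sequence with $m(0)=0$, and put $u=\log|P|$. Then, in $L^2(\T)$,
\begin{equation}\label{series}
-2u(\theta)=\sum_{d\ge1}\frac1d\,\hat m(d\theta).
\end{equation}
For $P=\prod_{a\le n}(1-z^a)$, the $d$-th term has peaks at the reduced fractions with denominator $d$. They contribute about $1/d$ to $\|u\|_1$ in each dyadic range of heights. Our task is to find such peaks for an arbitrary $m$ and to show that the other terms do not cancel them. The terms whose index does not divide $d$ are removed by an independence argument (Lemma~\ref{dil}). In the remaining terms, \eqref{minor} allows us to ignore all but the largest elements of the support of $m$. On those elements $m$ is almost periodic, because it takes integer values (Lemma~\ref{struct}), and this prevents cancellation.

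Several other ideas are borrowed. Testing against the extreme frequencies is the method of McGehee, Pigno and Smith \cite{mps}, and \eqref{minor} takes the place of their analytic multipliers. Bloom and Green \cite{bg} used that method to find initial segments of large additive energy. Sieving a series like \eqref{series} by small primes is due to Bourgain \cite{bou}. Lemma~\ref{dil} is in the spirit of Chang's lemma \cite{chang}. We also use Bukh's way of covering dilates \cite{bukh}, random sampling of characters as in Croot, {\L}aba and Sisask \cite{cls}, and rounding to integers as in Green and Sanders \cite{gs}.

Besides Mertens' estimate $\prod_{p\le V}(1-1/p)\asymp1/\log V$, we quote three standard results. The letter $p$ denotes a prime from now on.

\smallskip
(BSG) \emph{The Balog--Szemer\'edi--Gowers theorem} \cite[Theorem~2.31]{tv}. There is an absolute constant $C_0\ge1$ such that the following holds. Let $K_0\ge2$, and suppose that $x_1-x_2=x_3-x_4$ has at least $|X|^3/K_0$ solutions in a finite set $X\subset\Z$. Put $K=K_0^{C_0}$. Then there is a set $H=-H\subset\Z$ containing $0$ such that $|H|\le K|X|$, the set $H+H$ is covered by at most $K$ translates of $H$, and some translate of $H$ contains at least $|X|/K$ points of $X$.

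\smallskip
(H) \emph{Hoeffding's inequality} \cite{hoe}. If $Z_i$ are independent real random variables with $|Z_i|\le c_i$, then $\sum Z_i$ exceeds its mean by $x>0$ with probability at most $\exp(-x^2/(2\sum c_i^2))$.

\smallskip
(S) \emph{The fundamental lemma of the sieve} \cite[Theorem~2.5]{hr}. If $V\ge2$ and $\log x/\log V\to\infty$, then $(x,2x]$ contains $(1+o(1))\,x\prod_{p\le V}(1-1/p)$ integers with no prime factor $\le V$.

\section{Proof of Theorem~\ref{main}}
The proof depends on three lemmas. We state them here and prove them in the following sections.

\begin{lemma}\label{psh}
The function $\mathcal G(z,w)=\log|1+z|+\Re w$ is plurisubharmonic, and \eqref{minor} holds on $\mathbb{C}^2$. Consequently, if $g$ is an analytic polynomial vanishing at the origin, $w\in L^2(\T)$ and $S>0$, then
\begin{equation}\label{key}
\Re\int_{\T} w\ \le\ 2S\int_{\T}\log\left(1+\frac{|g+w|}S\right)+\frac1{2S}\int_{\T}|w|^2 .
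\end{equation}
\end{lemma}

\subsection{Preliminary reductions}\label{prelim}
Put
$$L=\log n,\quad \ell=\log L,\quad K=L^{13C_0},\quad V=K^{20},\quad D=\lceil e^{L^{1/5}}\rceil,\quad R=\log D.$$
Every fixed power of $K$ is $o(D)$, and every fixed power of $D$ is $n^{o(1)}$. We assume that
\begin{equation}\label{contra}\|u\|_1< cL^{6/5}\ell^{-3},\end{equation}
where $0<c\le1$ and $n$ is large in terms of $c$. We will reach a contradiction when $c$ is small. All implied constants are absolute, and in particular they do not depend on $c$.

We first bound $\hat m$. Let $\mu$ be the M\"obius function. By \eqref{series},
$$-2\sum_{d\le n^3}\frac{\mu(d)}d\,u(d\theta)=\hat m(\theta)+\sum_{k>n^3}\frac{\beta_k}k\,\hat m(k\theta),$$
where $|\beta_k|$ is at most the number of divisors of $k$, so that $\beta_k=O(k^{1/6})$. Apply Parseval's identity to each term of $\hat m$ separately. This shows that the last sum has $L^2$ norm $\ll n(\sum_{k>n^3}k^{-5/3})^{1/2}\ll1$. Hence $\|\hat m\|_1\ll L\|u\|_1+1$, and so
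\begin{equation}\label{apriori}\|m\|_\infty\le\|\hat m\|_1\le L^3.\end{equation}
Thus the set $A=\{a>0:m(a)\ne0\}$ has at least $n/L^3$ elements. Let $A_s$ consist of its $s$ largest elements, and let $m_s=m\one_{A_s}$.

Let $\mathcal D$ be the set of squarefree $d\le n^2$ with no prime factor $\le V$, including $d=1$. Define
$$F(\theta)=\sum_{d\in\mathcal D}\frac1d\,\hat m(d\theta).$$
If $\Pi=\prod_{p\le V}p$, then
$$-2\sum_{d\mid\Pi}\frac{\mu(d)}d\,u(d\theta)=\sum_{(d,\Pi)=1}\frac1d\,\hat m(d\theta).$$
The left side has $L^1$ norm $O(\ell\|u\|_1)$. On the right, the terms with $d>n^2$ have total $L^2$ norm $O(1)$, as above. The terms with $d\le n^2$ not squarefree have total $L^1$ norm $O(L^4/V)$ by \eqref{apriori}. Therefore
\begin{equation}\label{Fnorm}\|F\|_1\ll cL^{6/5}\ell^{-2}.\end{equation}

Next we choose a height. For $\lambda>0$ let
$$J(\lambda)=\lambda\int_{\T}\log\left(1+\frac{|F|^2}{\lambda^2}\right),\qquad J^*(\lambda)=\int_{\lambda D^{-60}<|F|\le\lambda D^3}|F| .$$
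Their integrals over $(0,\infty)$ against $d\lambda/\lambda$ are $\pi\|F\|_1$ and $63R\|F\|_1$. The interval $[n^{1/3},n^{1/2}]$ has logarithmic length $L/6$. So by \eqref{Fnorm} and Markov's inequality it contains a point $\lambda$, fixed from now on, with
\begin{equation}\label{lambda}J(\lambda)\ll cR\ell^{-2},\qquad J^*(\lambda)\ll R^2\ell^{-2}.\end{equation}
Notice that $\lambda D\le|A|$.

Write $\|\beta\|$ for the distance from $\beta$ to $\Z$. For $1\le k\le D$ let
$$\M_k=\{\beta\in\T:\ \|\beta-j/k\|\le D^{-10}\text{ for some $j$ coprime to $k$}\}.$$
These sets are pairwise disjoint.

\begin{lemma}\label{dil}
Let $\sigma$ be a measurable function on $\T$ with $0\le\sigma\le n^3$ and $\|\sigma\|_1\le K^3$. Then for every integer $t\neq0$
\begin{equation}\label{dil1}
\sum_{d\in\mathcal D,\ d>1}\frac1d\left|\int_{\T}\sigma(d\theta)e(t\theta)\,d\theta\right|\le K^{-6}
\end{equation}
and
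\begin{equation}\label{dil2}
\sum_{d\in\mathcal D}\ \sum_{k\le D,\ d\nmid k}\frac1d\int_{\T}\sigma(d\theta)\one_{\M_k}(t\theta)\,d\theta\le K^{-6}.
\end{equation}
\end{lemma}

\begin{lemma}\label{struct}
In the setting of \S\ref{prelim}, let $s\in[\lambda,\lambda D]$ be an integer. There are a nonempty set $B\subset A_s$ and an integer $t\ge1$ such that the quantities
$$b=\|m\one_B\|_1,\qquad v=\frac{m\one_B}b,\qquad \kappa=\sum_xv(x)m(x)=b\|v\|_2^2$$
satisfy $s/K\le b\le Ks$, $1\le\kappa\le K$,
\begin{equation}\label{st1}\|\hat m_s\hat v\|_2^2\le9\kappa b,\end{equation}
and, for all integers $1\le q\le D$ and $y\ge0$,
\begin{equation}\label{st2}\sum_x|v(x)|\,|m(qx+y+t)-m(qx+y)|\le D^{-50}.\end{equation}
\end{lemma}

\subsection{The main argument}
\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: the test function.}
Let $r$ be the largest integer with $K^{4r+2}\le D^{1/2}$, so that $R/\ell\ll r\le L$. For $1\le i\le r$ apply Lemma~\ref{struct} with $s_i=\lceil\lambda D^{1/2}K^{4i}\rceil$, and call the resulting objects $t_i,b_i,v_i,\kappa_i$. The intervals $(b_i/\lambda,2b_i/\lambda]$ are disjoint and lie in $[D^{1/2},D]$. Let $\mathcal E$ be the set of $d\in\mathcal D$ that belong to one of them.

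Whenever $d\in\mathcal E$ lies in the $i$-th interval, the letters $s,t,b,v,\kappa$ in a term indexed by $d$ stand for $s_i,t_i,b_i,v_i,\kappa_i$. Thus
\begin{equation}\label{match}b<\lambda d\le2b .\end{equation}
Only $O(x/V)$ integers in $(x,2x]$ are divisible by the square of a prime $>V$. So by (S) each of our intervals contributes $\gg1/\ell$ to $\sum_{d\in\mathcal E}1/d$, and
\begin{equation}\label{Lam}\Lambda:=\sum_{d\in\mathcal E}\frac\kappa d\gg R\ell^{-2}.\end{equation}
We will show that $\Lambda\le30J(\lambda)$.

Let $\Psi_N(\beta)=N^{-1}\sum_{\nu=0}^{N-1}e(\nu\beta)$. Then
$$|\Psi_N(\beta)|\le\min\left\{1,\frac1{2N\|\beta\|}\right\},\qquad|1-\Psi_N(\beta)|\le\pi N\|\beta\| .$$
Define
$$T=\sum_{d\in\mathcal E}T_d,\qquad T_d(\theta)=\hat v(d\theta)\,\Psi_{D^{15}}(dt\theta)\,\one_{\M_d}(t\theta).$$
We use Lemma~\ref{dil} with
$$\sigma=|\hat m|+\sum_{i=1}^r\left(2b_i|\hat v_i|^2+\frac{|\hat m_{s_i}|^2}{b_i}\right).$$
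This is allowed, because $\sigma\le n^3$ and $\|\sigma\|_1\le L^3+r(2K+L^6K)\le K^3$. Notice that $|\hat v_i|\le1$ and $|\hat m_{s_i}\hat v_i|\le\sigma$. For $d'\in\mathcal D$ and $d\in\mathcal E$ put
$$I(d',d)=\frac1{d'}\int_{\T}\sigma(d'\theta)\one_{\M_d}(t\theta)\,d\theta,$$
where $t$ belongs to $d$. There are at most $r$ values of $t$. Hence \eqref{dil2} and the disjointness of the sets $\M_d$ give, respectively,
\begin{equation}\label{I}
\sum_{d\in\mathcal E}\ \sum_{d'\in\mathcal D,\ d'\nmid d}I(d',d)\le K^{-5},\qquad
\sum_{d,d'\in\mathcal E}I(d',d)\le rK^3\sum_{d'\le D}\frac1{d'}\le K^4 .
\end{equation}

\emph{Step 2: replacing $FT$ by a trigonometric polynomial.}
For squarefree $q\le D$ let
$$\tau_q(\beta)=\Psi_{D^{15}}(q\beta)\prod_{p\mid q}\left(1-\Psi_{D^5}\big((q/p)\beta\big)\right).$$
We claim that if $d=d'q\in\mathcal E$, then
\begin{equation}\label{tau}
\tau_q(d'\beta)=\Psi_{D^{15}}(d\beta)\sum_{k:\ q\mid k\mid d}\one_{\M_k}(\beta)+O(D^{-3}).
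\end{equation}
If $\beta$ lies in no $\M_k$ with $k\mid d$, then $\|d\beta\|\ge D^{-10}$. The product over $p\mid q$ has modulus at most $q$, so the left side is $O(D^{-4})$. Now let $\beta\in\M_k$ with $k\mid d$, and let $p\mid q$. If $p\mid k$, then $\|(d/p)\beta\|\ge1/(2D)$, since $d$ is squarefree. If $p\nmid k$, then $\|(d/p)\beta\|\le D^{-9}$. The factor belonging to $p$ is therefore $1+O(D^{-4})$ in the first case and $O(D^{-4})$ in the second. This proves \eqref{tau}.

For $d\in\mathcal E$ and $q\mid d$ put $\Phi_{d,q}(\theta)=\hat m(\theta)\hat v(q\theta)\tau_q(t\theta)$. Define
$$\Phi(\theta)=\sum_{d\in\mathcal E}\ \sum_{d'q=d}\frac1{d'}\,\Phi_{d,q}(d'\theta),$$
$$w_0(\theta)=\sum_{d\in\mathcal E}\frac1d\,\overline{\hat m_s(d\theta)}\,\hat v(d\theta)\tau_1(dt\theta),\qquad
w_1(\theta)=\sum_{d\in\mathcal E}\frac1d\,\overline{\hat m_s(d\theta)}\,T_d(\theta).$$
Then
\begin{equation}\label{L1}\|\Phi-FT\|_1=o(1),\qquad\|w_0-w_1\|_1=o(1).\end{equation}
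Indeed, $FT$ is the sum of the terms $\hat m(d'\theta)T_d(\theta)/d'$ over $d'\in\mathcal D$ and $d\in\mathcal E$. Those with $d'\nmid d$ have total $L^1$ norm at most $K^{-5}$, by \eqref{I}. If $d=d'q$, then by \eqref{tau} the term differs from $\Phi_{d,q}(d'\theta)/d'$ by at most
\begin{equation}\label{diff}
\frac{\sigma(d'\theta)}{d'}\left(\sum_{k:\ q\mid k\mid d,\ k\ne d}\one_{\M_k}(t\theta)+O(D^{-3})\right).
\end{equation}
In this sum $\operatorname{lcm}(d',k)=d\neq k$. So $d'\nmid k$, and the pair $(d',k)$ determines $d$. By \eqref{dil2}, the integrals of \eqref{diff} add up to at most $rK^{-6}+O(K^3/D)$. This gives the first estimate in \eqref{L1}. The $d$-th term of $w_0-w_1$ is also bounded by \eqref{diff}, with $q=1$, and this gives the second.

\emph{Step 3: the analytic part.}
Write $\tau_q(\beta)=\sum_\nu c_\nu e(\nu\beta)$. Then $0\le\nu\le D^{17}$ and $\sum|c_\nu|\le D$. The sum $\sum c_\nu$ is $1$ for $q=1$ and $0$ for $q>1$. Put $\gamma_q(y)=\sum_xv(x)m(qx+y)$. Since $m$ is even, the Fourier coefficient of $\Phi_{d,q}$ at a frequency $-y\le0$ is
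\begin{equation}\label{coef}
\sum_\nu c_\nu\gamma_q(y+\nu t)=\gamma_q(y)\sum_\nu c_\nu+O(D^{-32}),
\end{equation}
where we used \eqref{st2}.

Let $q>1$. The coefficients \eqref{coef} are $O(D^{-32})$. If $x\in A_s$, $y\ge0$ and $m(qx+y)\neq0$, then $qx+y\in A_s$. So the absolute sum of these coefficients is at most $D\|m_s\|_1\le\lambda D^3$. Hence the part of $\Phi_{d,q}$ with frequencies $\le0$ has $L^2$ norm $O(\sqrt\lambda D^{-14})$. Let $w_2$ be the part with frequencies $\le0$ of the sum of all terms of $\Phi$ with $q>1$. There are at most $D^2$ such terms, so
\begin{equation}\label{w2}\int_{\T}w_2=o(1),\qquad\|w_2\|_2=o(\sqrt\lambda).\end{equation}

Let $q=1$. The frequencies of $\hat m-\overline{\hat m_s}$ exceed $-\min A_s$, and those of $\hat v(\theta)\tau_1(t\theta)$ are at least $\min A_s$. So the product of these two functions has only positive frequencies. It follows that
$$g=\Phi-w_0-w_2$$
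is an analytic polynomial vanishing at the origin. It also follows that $\int w_0=\sum_{d\in\mathcal E}d^{-1}\int\Phi_{d,1}$. This equals $\Lambda+o(1)$ by \eqref{coef}, because $\gamma_1(0)=\kappa$. Put $w=w_1+w_2$. By \eqref{L1} and \eqref{w2},
\begin{equation}\label{gw}\int_{\T}w=\Lambda+o(1),\qquad\|g+w-FT\|_1=o(1).\end{equation}

\emph{Step 4: the quadratic terms.}
Suppose that functions $\varphi_d$, $d\in\mathcal E$, satisfy
$$|\varphi_d(\theta)|^2\le d^{-1}\sigma(d\theta)\one_{\M_d}(t\theta).$$
Then $\int|\varphi_d\varphi_{d'}|\le(I(d',d)I(d,d'))^{1/2}$. If $d'>d$, then $d'\nmid d$. So by \eqref{I} and the Cauchy--Schwarz inequality,
$$\Big\|\sum_d\varphi_d\Big\|_2^2\le\sum_d\|\varphi_d\|_2^2+2K^{-1/2}.$$
By \eqref{match}, this applies to the terms of $\sqrt\lambda\,T$ and to the terms of $w_1/\sqrt\lambda$. In the first case $\|\varphi_d\|_2^2\le\lambda\kappa/b\le2\kappa/d$. In the second case \eqref{st1} gives $\|\varphi_d\|_2^2\le9\kappa b/(\lambda d^2)\le9\kappa/d$. Since $\Lambda\to\infty$, we obtain with \eqref{w2} that
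\begin{equation}\label{L2}\lambda\|T\|_2^2\le(2+o(1))\Lambda,\qquad\|w\|_2^2\le(9+o(1))\lambda\Lambda .\end{equation}

\emph{Step 5: the minorant.}
Apply \eqref{key} with $S=10\lambda$. For $x,y\ge0$ we have
$$\log(1+x+y)\le\log(1+x)+y,\qquad2\log(1+xy)\le\log(1+x^2)+y^2 .$$
So \eqref{gw} and \eqref{L2} give
\[\begin{split}
\Lambda&\le20\lambda\int_{\T}\log\left(1+\frac{|F|}\lambda\cdot\frac{|T|}{10}\right)+\frac{\|w\|_2^2}{20\lambda}+o(1)\\
&\le10J(\lambda)+\frac{\lambda\|T\|_2^2}{10}+\frac{\|w\|_2^2}{20\lambda}+o(1)
\le10J(\lambda)+\left(\frac{13}{20}+o(1)\right)\Lambda .
\end{split}\]
Thus $\Lambda\le30J(\lambda)$. By \eqref{lambda} and \eqref{Lam} this is impossible if $c$ is a small enough absolute constant. Hence \eqref{contra} is false.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By M\"obius inversion $P=\pm\prod_a(1-z^a)^{m(a)}$ with integers $m(a)$. The order of the zero at $1$ is $n=\sum m(a)\le\sum|m(a)|$, and the right side of \eqref{mainineq} increases for large $n$. The function $\log|P|$ has mean zero, so
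$$\int_{\T}\big|\log|P|\big|=2\int_{\T}\log^+|P|\le2\log\max_{\T}|P|.$$
It remains to apply Theorem~\ref{main}.
\end{proof}

\section{Proof of Lemma~\ref{psh}}
The function $\mathcal G$ is the logarithm of the modulus of the entire function $(1+z)e^w$, so it is plurisubharmonic. Put $\rho=|1-w|$ and $\xi=|z+\bar w|$. Then $|1+z|\le\rho+\xi$ and $\frac12|w|^2-\Re w=\frac12(\rho^2-1)$. So \eqref{minor} follows from
$$\log\frac{\rho+\xi}{(1+\xi)^2}\le\frac{\rho^2-1}2 .$$
If $\rho\ge1/2$, then $\rho+\xi\le\rho(1+\xi)^2$, and $\log\rho\le(\rho^2-1)/2$. If $\rho<1/2$, then $\rho+\xi\le(1+\xi)^2/2$, and $-\log2<-1/2$. This proves \eqref{minor}. Equality holds at the origin.

Now apply \eqref{minor} at the point $(g/S,\bar w/S)$ and integrate over $\T$. The sub-mean value property gives $\int\log|1+g/S|\ge0$, and \eqref{key} follows. \qed

\section{Proof of Lemma~\ref{dil}}
Both estimates come from the next lemma. In this section $p$ runs over the primes in $(V,n^2]$.

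\begin{lemma}\label{indep}
Let $\sigma$ and $t$ be as in Lemma~\ref{dil}, and let $a\ge1$ be an integer. Suppose that the measurable functions $G_p:\T\to[-1,1]$ satisfy
\begin{equation}\label{coset}\frac1p\sum_{j=1}^pG_p(\beta+j/p)\le\frac1V\quad\text{for all }\beta .\end{equation}
Then
$$\sum_p\frac1p\int_{\T}\sigma(ap\theta)G_p(t\theta)\,d\theta\le8K^3\sqrt{L/V}.$$
\end{lemma}

\begin{proof}
Let $Q=\prod_pp$ and $Z(\beta)=\sum_pp^{-1}G_p((Q/p)\beta)$. Replace $\theta$ by $(Q/p)\theta$ in the $p$-th integral. The sum becomes $\int\sigma(aQ\theta)Z(t\theta)\,d\theta$.

Fix $\beta$ and choose $j$ uniformly modulo $Q$. By the Chinese remainder theorem, the terms of
$$Z(\beta+j/Q)=\sum_p\frac1pG_p\big((Q/p)\beta+j/p\big)$$
are independent. Their sum has mean at most $3L/V$, and $\sum p^{-2}\le2/V$. By (H), the sum exceeds $7\sqrt{L/V}$ with probability at most $n^{-4}$.

Integrating over $\beta$, we find that $Z\le7\sqrt{L/V}$ outside a set of measure at most $n^{-4}$. The same is true of $Z(t\theta)$. Since $Z\le3L$ and $\sigma\le n^3$, the exceptional set contributes at most $3L/n$, and the lemma follows.
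\end{proof}

\noindent{\bf Continuation of the proof of Lemma~\ref{dil}.}
In \eqref{dil1} write each $d$ as $ap$ for some prime factor $p$. For fixed $a$ take $G_p(\beta)=\cos2\pi(\beta+\alpha_p)$, with $\alpha_p$ chosen so that
$$\int_{\T}\sigma(ap\theta)G_p(t\theta)\,d\theta=\left|\int_{\T}\sigma(ap\theta)e(t\theta)\,d\theta\right| .$$
The averages in \eqref{coset} vanish. So the left side of \eqref{dil1} is at most
\begin{equation}\label{total}8K^3\sqrt{L/V}\sum_{a\le n^2}\frac1a\le K^{-6}.\end{equation}

In \eqref{dil2} the number $d$ is squarefree and does not divide $k$. Hence $d=ap$ for some $p\nmid k$. Let $G_p$ be the indicator of the union of the sets $\M_k$ with $k\le D$ and $p\nmid k$. The left side of \eqref{dil2} is again at most \eqref{total}, once \eqref{coset} is verified.

Suppose that $p\le D^5$. If $p$ divides neither $k$ nor $k'$, then $j/k-j'/k'$ is at distance at least $1/(pkk')\ge D^{-7}$ from every fraction with exact denominator $p$. So $G_p$ is nonzero at no more than one of the points $\beta+j/p$, and the average is at most $1/p<1/V$.

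Suppose that $p>D^5$. The support of $G_p$ consists of at most $D^2$ arcs of length $2D^{-10}$. So the average is at most $D^2(2D^{-10}+1/p)<1/V$. \qed

\section{Proof of Lemma~\ref{struct}}
We use Lemma~\ref{psh} twice, in the following form. Let $h$ be a finitely supported real sequence. Let $g$ be the part of $\hat m\hat h$ with positive frequencies, and let $w$ be the rest. Since $m$ is even, \eqref{key} becomes
\begin{equation}\label{key2}
\sum_xh(x)m(x)\le2S\int_{\T}\log\left(1+\frac{|\hat m\hat h|}S\right)+\frac1{2S}\sum_{y\ge0}\Big(\sum_xh(x)m(x+y)\Big)^2 .
\end{equation}

\subsection{Additive structure of $A_s$}
Take $h=s^{-1}\operatorname{sgn}(m)\one_{A_s}$ and $S=s/L^7$ in \eqref{key2}. The left side is at least $1$. By the inequality $\log(1+x)\le x^{2/3}$, H\"older's inequality and \eqref{apriori}, the first term on the right is at most
$$2S^{1/3}\|\hat m\|_1^{2/3}\|h\|_2^{2/3}\le2L^{-1/3}\le\tfrac12 .$$
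In the second term only points $x+y\in A_s$ occur. So it is at most $L^6E/(2Ss^2)$, where $E$ counts the solutions of $x_1-x_2=x_3-x_4$ in $A_s$. Thus $E\ge s^3/L^{13}$. Let $H$ be given by (BSG) with $X=A_s$ and $K_0=L^{13}$. Then $s/K\le|H|\le Ks$.

Write $jH$ for the $j$-fold sumset of $H$, and $q\cdot H=\{qx:x\in H\}$. The set $jH$ is covered by $K^{j-1}$ translates of $H$. If $q\cdot H\subset Y+H$, then $(2q)\cdot H$ and $(2q+1)\cdot H$ lie in $2\cdot Y+3H$. By induction,
\begin{equation}\label{dilate}q\cdot H\text{ is covered by at most }K^{2\log_2q}\text{ translates of }H.\end{equation}

For a finite set $X\subset\Z$ and $N>0$ put
$$X[N]=\{a\in X:\ |X\cap(a+2H)|\ge N\}.$$
This set has two properties.
\begin{enumerate}
\item[(a)] $X[N]$ is covered by at most $K^3|X|/N$ translates of $H$.
\item[(b)] Every translate of $H$ contains fewer than $N$ points of $X\setminus X[N]$.
\end{enumerate}
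For (a), take a maximal family of disjoint sets $a+2H$ with $a\in X[N]$. It has at most $|X|/N$ members, and the corresponding sets $a+4H$ cover $X[N]$. For (b), observe that a translate of $H$ containing $a$ lies in $a+2H$.

\subsection{The set $B$}
The sets $B_j=A_s[sK^{-1-8j}]$, $j\ge0$, increase with $j$, and $|B_0|\ge s/K$ by (BSG). Hence $s/K\le\|m\one_{B_j}\|_2^2\le Ks$ for all $j$. So there is $j\le\log_2K$ with
$$\|m\one_{B_{j+1}}\|_2\le2\|m\one_{B_j}\|_2 .$$
Put $B=B_j$. The bounds for $b$ and $\kappa$ hold because $1\le|m|\le L^3$ on $B$. We also have
\begin{equation}\label{vsup}\|v\|_1=1,\qquad\|v\|_\infty\le L^3K/s,\qquad\|m\one_B\|_2^2=\kappa b .\end{equation}

By (a), $B$ is covered by at most $K^{4+8j}$ translates of $H$. By (b), each translate of $B$ then contains at most $sK^{-5}$ points of $A_s\setminus B_{j+1}$. Let $m'=m\one_{A_s\setminus B_{j+1}}$. The sequence $y\mapsto\sum_xv(x)m'(x+y)$ is bounded by $L^6K^{-4}$ and has $\ell^1$ norm at most $L^3s$. Therefore
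$$\|\widehat{m'}\hat v\|_2^2\le L^9K^{-4}s\le s/K\le\kappa b .$$
The sequence $m_s-m'$ has $\ell^2$ norm at most $2\sqrt{\kappa b}$, and $|\hat v|\le1$. This proves \eqref{st1}.

Notice that $K^{4+8j}=e^{O(\ell^2)}\le D$. By \eqref{dilate}, for each $q\le D$,
\begin{equation}\label{qB}q\cdot B\text{ is covered by at most }K_1:=DK^{3R}\text{ translates of }H.\end{equation}

\subsection{Approximation of $m$}
Put
$$X=A_{\lfloor\lambda D\rfloor},\qquad x_0=\min X,\qquad N=\lambda D^{-55},$$
$$X'=X[N/K_1],\qquad\Omega=(X'+2H)\cap[x_0,\infty).$$
By (a) and the bound $|3H|\le K^3s$,
\begin{equation}\label{Omega}|\Omega|\le Ne^{O(R\ell)}.\end{equation}
Let $M=R^2\ell^{-3/2}$, and let $\mathcal C$ be the convex hull of the functions $x\mapsto M\cos2\pi(\theta x+\alpha)$ with $\theta,\alpha\in\T$. We claim that some $\phi\in\mathcal C$ satisfies
\begin{equation}\label{approx}|m(x)-\phi(x)|\le1/4\quad\text{for all but at most $N$ points }x\in\Omega .\end{equation}

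Let $h$ be a real sequence supported on $\Omega$ with $\max\{\|h\|_1,\sqrt N\|h\|_2\}=1$. Apply \eqref{key2} with $S=\lambda D^2$. By Young's inequality the last term is at most $\|m\one_X\|_2^2/S\le L^6/D$. Further, $|\hat m|\le|F|+\Sigma$, where
$$\Sigma(\theta)=\sum_{d\in\mathcal D,\ d>1}\frac1d|\hat m(d\theta)|,\qquad\|\Sigma\|_1\le K .$$
By \eqref{dil1} with $\sigma=|\hat m|$, the Fourier coefficients of $\Sigma$ at nonzero frequencies have modulus at most $K^{-6}$. Hence
$$\left(\int_{\T}\Sigma|\hat h|\right)^2\le K\int_{\T}\Sigma|\hat h|^2\le K\left(K\|h\|_2^2+K^{-6}\|h\|_1^2\right)=o(1).$$
We obtain
$$\sum_xh(x)m(x)\le2S\int_{\T}\log\left(1+\frac{|F\hat h|}S\right)+o(1).$$
Split the first term on the right according to the size of $|F|$.
\begin{itemize}
\item The set $|F|\le\lambda D^{-60}$ contributes at most $2(\lambda D^{-60}\|F\|_1)^{1/2}\|h\|_2=o(1)$, by the Cauchy--Schwarz inequality.
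\item The set $|F|>\lambda D^3$ contributes at most $2D^{-1/2}\|F\|_1=o(1)$, since $\log(1+x)\le\sqrt x$ and $|\hat h|\le1$.
\item The remaining set contributes at most $2J^*(\lambda)\|\hat h\|_\infty\le M\|\hat h\|_\infty$, by \eqref{lambda}.
\end{itemize}
All errors are uniform in $h$. Thus for large $n$
$$\sum_xh(x)m(x)\le M\|\hat h\|_\infty+\tfrac18\|h\|_1+\tfrac18\sqrt N\|h\|_2 .$$
By homogeneity this holds for every $h\in\mathbb{R}^\Omega$. The right side is the support function of the compact convex set
$$\left\{\phi|_\Omega+\psi_1+\psi_2:\ \phi\in\mathcal C,\ \|\psi_1\|_\infty\le\tfrac18,\ \|\psi_2\|_2\le\tfrac18\sqrt N\right\}\subset\mathbb{R}^\Omega .$$
By the separation theorem this set contains $m|_\Omega$. Since $|\psi_2|>1/8$ at no more than $N$ points, \eqref{approx} is proved.

\subsection{The almost period $t$}
The function $\phi$ is the mean of a random function $M\cos2\pi(\theta x+\alpha)$. Let $\phi^*$ be the average of $k$ independent copies, with frequencies $\theta_1,\dots,\theta_k$. By (H), for each $x$ the probability that $|\phi^*(x)-\phi(x)|>1/8$ is at most $2\exp(-k/(128M^2))$. By \eqref{Omega} we can choose
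$$k\ll M^2R\ell\ll L\ell^{-2}$$
so that the expected number of such $x\in\Omega$ is at most $N$. Fix a sample with at most $N$ such points. Then $|m-\phi^*|\le3/8$ on $\Omega$, outside an exceptional set of at most $2N$ points.

Divide $\T^k$ into $\lceil100M\rceil^k=e^{O(L/\ell)}$ cubes of side at most $1/(100M)$. Since $|H|\ge s/K\ge n^{1/4}$, two of the points $(x\theta_1,\dots,x\theta_k)$ with $x\in H$ lie in the same cube. So there is a positive $t\in2H$ with $\|t\theta_i\|\le1/(100M)$ for all $i$. Then $|\phi^*(x+t)-\phi^*(x)|<1/8$ for every $x$. If $x$ and $x+t$ lie in $\Omega$ and neither is exceptional, it follows that $|m(x+t)-m(x)|<1$. As $m$ takes integer values, $m(x+t)=m(x)$.

Let $Y=\{x\ge x_0:\ m(x+t)\ne m(x)\}$. If $x\in Y$, then at least one of $x$, $x+t$ belongs to $X$. If one of them belongs to $X'$, then both lie in $\Omega$, and so one of them is exceptional. There are at most $4N$ such $x$. Otherwise $x$ or $x+t$ belongs to $X\setminus X'$. By (b), each translate of $H$ contains at most $2N/K_1$ such $x$. In view of \eqref{qB}, each translate of $q\cdot B$ contains at most $6N$ points of $Y$.

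Finally, $qx+y\ge x_0$ for $x\in B$, $q\ge1$ and $y\ge0$. By \eqref{apriori} and \eqref{vsup}, the left side of \eqref{st2} is at most
$$6N\cdot\frac{L^3K}s\cdot2L^3\le12L^6KD^{-55}\le D^{-50}.$$
This completes the proof of Lemma~\ref{struct}. \qed

\end{document}
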